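# The independence ratio of $K_s$-free graphs with no large clique minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex triangle-free graph with no $K_t$ minor has an independent set of size $\Omega(n(\log t)^{1/3}/t^{2/3})$, and that this is best possible up to the constant. For $K_s$-free graphs we determine the answer up to a polylogarithmic factor, for every $s$. This gives the correct exponent in a problem of Norin, Dvořák–Yepremyan and Bucić–Fox–Sudakov. The proof rests on a splitting theorem: deleting $\varepsilon n$ vertices from a $K_t$-minor-free graph suffices to leave components with $O_\varepsilon(t^2\log t)$ edges each. We also obtain the optimal order of clique minors in small-set vertex expanders.

## 1. Introduction

Graphs are finite and simple, and logarithms are natural. We write $|G|$, $e(G)$, $\Delta(G)$ and $\alpha(G)$ for the order, number of edges, maximum degree and independence number of $G$. Let $h(G)$ be the largest order of a clique minor of $G$, and let $\rho(G)=|G|/\alpha(G)$.

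### The problem

Duchet and Meyniel [7] proved that $h(G)\ge\rho(G)/2$. Norin asked whether triangle-free graphs satisfy a better bound. Dvořák and Yepremyan [8] showed that they do, obtaining $h\ge\rho^{1+1/26}$ for large $\rho$, and asked about $K_s$-free graphs. Bucić, Fox and Sudakov [5] proved that $K_s$-free graphs with large $\rho$ satisfy
$$h\ge\rho^{\,1+\frac1{10(s-2)}},$$
and noted that this is tight up to the constant 10. This is the best general bound we know of. We show that the correct constant is 2, and for $s=3$ we also find the logarithmic factor.

Let $f_s(t)$ be the supremum of $\rho(G)$ over all $K_s$-free graphs $G$ with no $K_t$ minor.

**Theorem 1.**

(a) Every triangle-free graph satisfies $h\ge c\,\rho^{3/2}\sqrt{\log\rho}$, where $c>0$ is absolute. This is sharp:
$$f_3(t)=\Theta\!\left(\frac{t^{2/3}}{(\log t)^{1/3}}\right).$$

(b) For fixed $s\ge4$, every $K_s$-free graph satisfies $h\ge c_s\,\rho^{\,1+\frac1{2(s-2)}}$, where $c_s>0$. The exponent is sharp:
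$$t^{\frac{2s-4}{2s-3}}(\log t)^{-O_s(1)}\le f_s(t)\le O_s\big(t^{\frac{2s-4}{2s-3}}\big).$$

### A splitting theorem

Put
$$\psi(x)=\frac{x+1}{\log(x+2)}.$$
This function is increasing and greater than 1 on $[0,\infty)$.

**Theorem 2.** There is an absolute constant $A$ such that, for every $0<\varepsilon<1$, every graph $G$ has a set $S$ of at most $\varepsilon|G|$ vertices for which each component $C$ of $G-S$ satisfies
$$|C|\,\psi(\Delta(C))\le A\,\varepsilon^{-104}\,h(G)^2 .$$
In particular, if $G$ has no $K_t$ minor, each component has $O_\varepsilon(t^2\log t)$ edges.

Lin [17] and Conroy, Le and Spalding-Jamieson [6] recently proved the Alon–Seymour–Thomas separator conjecture. Their theorem gives components with $O_\varepsilon(t^2)$ *vertices*. Combined with the Kostochka–Thomason theorem, it bounds the number of edges of a component by $O_\varepsilon(t^3\sqrt{\log t})$.

Theorem 2 comes from a result on vertex expanders. Let $N(X)$ be the set of vertices outside $X$ with a neighbour in $X$. An $n$-vertex graph is an *$a$-expander* if $|N(X)|\ge a|X|$ whenever $|X|\le n/2$.

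**Theorem 3.** There is an absolute constant $a_0>0$ such that the following holds for $0<a\le a_0$ and every integer $d\ge1$. If an $n$-vertex $a$-expander $G$ has a subgraph $F$ with $\Delta(F)\le d$ and $e(F)\ge adn$, then
$$h(G)^2\ge a^{103}\,n\,\psi(d).$$

Li, Xu and Zhou [16] proved $h(G)=\Omega(\sqrt{nd/\log d})$ when $G$ itself has maximum degree at most $d$ and *edge* expansion $\Omega(d)$. In Theorem 3 the degrees of $G$ are unrestricted, and $F$ need not expand at all. For example, $F$ may be a disjoint union of cliques.

We record two further consequences. An $n$-vertex graph is a *$(\beta,t)$-expander* if $|N(X)|\ge t|X|$ whenever $|X|\le\beta n/t$. Improving on Krivelevich and Sudakov [15], Krivelevich and Nenadov [14] proved $h=\Omega_\beta(\sqrt{nt/\log n})$ for these graphs when $t$ is large.

**Corollary 4.** For $0<\beta<1$ and $2\le t\le\beta n$, every $n$-vertex $(\beta,t)$-expander has $h=\Omega_\beta(\sqrt{nt/\log t})$.

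This matches the order of the largest clique minor in a random graph of average degree $\Theta(t)$ [9].

**Corollary 5.** Suppose $G$ has average degree $d\ge2$, and every subgraph of average degree at least $d/2$ has at least $b\ge2$ vertices. Then $h(G)=\Omega(\sqrt{bd/\log d})$.

Under this hypothesis Wang and Yang [21], also building on [16], found a minor of average degree $\Omega(\sqrt{bd})$. That gives $h(G)=\Omega(\sqrt{bd/\log(bd)})$.

### Method

We use the key idea of Li, Xu and Zhou [16]. They first build many small connected sets whose neighbourhoods are large and overlap little. A small vertex deletion then harms few of these sets, so they can be joined through an expanding remainder that is repeatedly pruned.

Their joining step uses random walks and needs edge expansion. We replace it by merging the sets in pairs, choosing partners that are close in the remainder and have few common neighbours. Almost no edges become parallel, and the lengths of the connecting paths form a convergent series. A random grouping then gives an almost complete minor, which we complete using Lin's connected hitting set theorem. We have not optimised the exponents 103 and 104.

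## 2. Tools

We use three known results.

**(T1)** (Kostochka [12], Thomason [20].) A graph of average degree at least $r\ge3$ has $h\ge c\,r/\sqrt{\log r}$, with $c>0$ absolute.

**(T2)** (Lin [17]; see also [6].) For $t\ge3$, every $n$-vertex $K_t$-minor-free graph has a set of at most $14t\sqrt n$ vertices whose deletion leaves components of order at most $2n/3$.

**(T3)** (Lin's hitting set theorem [17], with his $\ell=2/a$.) Let $H$ be an $a$-expander on $N$ vertices, with $0<a\le1$. Let $k\ge3$, and let $A_1,\dots,A_k\subseteq V(H)$ have size at least $N/k$; repetitions are allowed. Then some connected set of at most $22k/a$ vertices meets every $A_i$.

We also use two elementary facts. First, components of order at most $2n/3$ and total order at most $n$ can be divided into two groups, each of total order at most $2n/3$. Second, in an $N$-vertex $a$-expander with $a\le1$, the set $B_r(X)$ of vertices within distance $r$ of $X$ satisfies
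$$|B_r(X)|>N/2\quad\text{or}\quad|B_r(X)|\ge(1+a)^r|X|\ge e^{ar/2}|X|.\tag{1}$$

**Lemma 6.** Let $H$ be an $a$-expander on $N$ vertices, with $0<a\le1$. If $1\le q\le k$ and $A_1,\dots,A_q\subseteq V(H)$ have size at least $N/k$, then some connected set of at most $71\sqrt{qk}/a$ vertices meets them all.

*Proof.* Let $r=\lceil(2/a)\log(k/q)\rceil$. By (1), each $B_r(A_i)$ has at least $N/(3q)$ vertices. Apply (T3) to these sets, each listed three times, and then add a path of length at most $r$ to each $A_i$. The resulting connected set has size at most $66q/a+qr\le71\sqrt{qk}/a$. ∎

The next lemma is the vertex analogue of [16, Lemma 3.1]. Similar pruning appears in [13, 18].

**Lemma 7 (reservoir).** Let $G$ be an $n$-vertex $a$-expander with $a\le1/5$, and start with $U=V(G)$. Suppose we repeatedly *spend* a subset of the current $U$, removing it from $U$. Suppose the total number $y$ of spent vertices never exceeds $an/16$. Then after each step we can remove further vertices from $U$ so that
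$$G[U]\text{ is an }(a/4)\text{-expander}\qquad\text{and}\qquad n-|U|\le5y/a.$$

*Proof.* Every set $Z$ with $|Z|\le5n/8$ has $|N(Z)|\ge a|Z|/2$. This is immediate if $|Z|\le n/2$. Otherwise, expansion of $V(G)\setminus(Z\cup N(Z))$ gives $|N(Z)|\ge a(n-|Z|)/(1+a)\ge a|Z|/2$.

Now let $Z$ be the set of vertices removed but not spent. We maintain
$$|N(Z)\cap U|\le a|Z|/4\qquad\text{and}\qquad|Z|\le4y/a\le n/4.$$
Spending preserves both conditions. If some $X\subseteq U$ has $|X|\le|U|/2$ and $|N(X)\cap U|<a|X|/4$, move $X$ to $Z$. The first condition persists, and the new $Z$ has size at most $5n/8$. Hence
$$a|Z|/2\le|N(Z)|\le y+a|Z|/4,$$
which gives the second condition. Repeat until no such $X$ exists. ∎

In Sections 3 and 4, $G,F,a,d,n$ are as in Theorem 3. We take $a_0$ small enough that a spare factor of $a$ absorbs any absolute constant.

## 3. Merging without losing edges

**Proposition 8.** Suppose $d\ge a^{-100}$. Let $L=2^K$, where $K\ge0$ is an integer and $L^2\le a^8n/d$. Then there are a set $U\subseteq V(G)$, a family $\mathcal P$ of disjoint connected subsets of $V(G)\setminus U$, and a graph $\Gamma$ on $\mathcal P$ such that:

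1. $|U|\ge n/2$, and $G[U]$ is an $(a/4)$-expander;
2. there are pairwise disjoint sets $R(P)\subseteq N(P)\cap U$, for $P\in\mathcal P$, each of size at least $L$; in particular $|\mathcal P|\le n/L$;
3. sets adjacent in $\Gamma$ are joined by an edge of $G$;
4. $\Delta(\Gamma)\le Ld$ and $e(\Gamma)\ge a^{26}nd$.

*Proof.* Repeatedly delete from $F$ the vertices of degree less than $ad/2$. We may thus assume that $e(F)\ge adn/2$ and that all degrees of $F$ lie in $[ad/2,d]$. Put
$$p=a^{12},\qquad D=2pd,\qquad q=\lfloor a/(8p)\rfloor,\qquad M=n/q.$$
Then
$$D\ge a^{-88},\qquad M\le a^{10}n,\qquad qD\le ad/4,\qquad MD\le32p^2dn/a.\tag{2}$$

**Step 1: roots with private neighbourhoods.** Select each vertex of $F$ independently with probability $p$. Call a vertex *heavy* if it has more than $D$ selected $F$-neighbours. Call a selected vertex a *root* if it is not heavy and at least half of its $F$-neighbours are not heavy.

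Fix $xy\in E(F)$ and condition on $x$ and $y$ being selected. By Chebyshev's inequality, any given vertex is heavy with probability at most $pd/(pd-2)^2\le a$. By Markov's inequality, each of $x,y$ fails to be a root with probability at most $3a$. So, unconditionally, both are roots with probability at least $p^2/2$. Fix an outcome in which the set $X$ of roots satisfies
$$e(F[X])\ge ap^2dn/4.\tag{3}$$
By definition, $\Delta(F[X])\le D$.

Each root has at least $ad/4$ non-heavy $F$-neighbours, and each non-heavy vertex is $F$-adjacent to at most $D$ roots. Since $qD\le ad/4$, Hall's theorem gives pairwise disjoint sets $Q_x\subseteq N_F(x)$ of size $q$, for $x\in X$. In particular $|X|\le M$.

**Step 2: pieces.** Start the reservoir $U$ of Lemma 7 and spend $X$. We check in Step 4 that at most $a^7n$ vertices are ever spent. Thus $G[U]$ is always an $(a/4)$-expander, and $n-|U|\le5a^6n$.

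Call a vertex of $F$ *usable* if it lies in $U$ and has at least $ad/4$ $F$-neighbours in $U$. An unusable vertex stays unusable. An unusable vertex of $F$ that lies in $U$ has more than $ad/4$ $F$-neighbours outside $U$. Hence the number of unusable vertices of $F$ is always at most
$$(1+4/a)\cdot5a^6n\le25a^5n.\tag{4}$$

We maintain a family of disjoint connected sets outside $U$, called *pieces*. A piece of *level* $k$ contains exactly $2^k$ roots. Initially the pieces are the single roots. Let $Q(P)$ be the union of the sets $Q_x$ over the roots $x\in P$. Whenever fewer than half the vertices of $Q(P)$ are usable, we call $P$ *dead* and discard it at once.

Let $\Gamma$ be the graph on the current pieces in which two pieces are adjacent if $F[X]$ has an edge between them. A level-$k$ piece has degree at most $D_k:=2^kD$ in $\Gamma$. At most $M_k:=M/2^k$ pieces of level $k$ are ever formed.

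**Step 3: the rounds.** For $k=0,\dots,K-1$, put
$$\eta_k=a^4(2^{-k}+2^{k-K}),\qquad\text{so that}\qquad\sum_k\eta_k\le3a^4.$$
During round $k$, every piece has level $k$ or $k+1$. Call two level-$k$ pieces *compatible* if they have at most $\eta_kD_k$ common neighbours in the current $\Gamma$.

*Claim.* If more than $\eta_kM_k$ pieces of level $k$ remain, then for some compatible pair $P,P'$ there is a path in $G[U]$ from $Q(P)$ to $Q(P')$ with at most $(k+1)/a^2$ vertices.

To prove this, note that at most $2D_k^2$ two-edge paths of $\Gamma$ start at a given level-$k$ piece. That piece is therefore incompatible with at most $2D_k/\eta_k$ others. Greedily choose $z$ pairwise compatible level-$k$ pieces, where, by (2),
$$z>\frac{\eta_k^2M_k}{3D_k}\ge\frac{\eta_k^2\,n}{4^k\,ad}.$$
The two terms of $\eta_k$ give, respectively,
$$z>\frac{a^7n}{16^kd}\qquad\text{and}\qquad z>\frac{a^7n}{L^2d}\ge4.$$

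Choose a usable vertex in $Q(P)$ for each of these pieces $P$, and let $r=\lfloor(k+1)/(3a^2)\rfloor$. By (1), the ball of radius $r$ in $G[U]$ about a usable vertex has size at least
$$\min\Big\{\frac n4,\ \frac{ad}4e^{a(r-1)/8}\Big\}\ge\min\Big\{\frac n4,\ \frac{16^kd}{a^7}\Big\}>\frac nz.$$
So two of the $z$ balls meet. This gives a path with at most $2r+1\le(k+1)/a^2$ vertices and proves the claim.

While the claim applies, spend such a path, and merge it with $P$ and $P'$ into a piece of level $k+1$. When at most $\eta_kM_k$ pieces of level $k$ remain, discard them and end the round.

**Step 4: accounting.** At every stage, the number of spent vertices is at most
$$M+\sum_{k\ge0}\frac{M}{2^{k+1}}\cdot\frac{k+1}{a^2}\le\frac{3M}{a^2}\le a^7n,$$
as promised. The graph $\Gamma$ loses edges in three ways.

- *Merging.* A merge in round $k$ loses at most $\eta_kD_k+1$ edges. The total is at most $\frac32a^4MD+M$.
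- *Ends of rounds.* These lose at most $\sum_k\eta_kM_kD_k\le3a^4MD$ edges.
- *Dead pieces.* Their sets $Q(P)$ are pairwise disjoint and at least half unusable. By (4), dead pieces contain at most $50a^5n/q\le a^4M$ roots in total. Discarding them loses at most $a^4MD$ edges.

By (2), the total loss is at most $7a^4MD\le ap^2dn/8$. By (3), the final graph has at least $ap^2dn/8\ge a^{26}nd$ edges. Every final piece has level $K$, and so has degree at most $LD\le Ld$. Finally, let $R(P)$ be the set of usable vertices in $Q(P)$. It has size at least $Lq/2\ge L$. ∎

## 4. Proof of Theorem 3

**Case 1: $d<a^{-100}$.** Apply (T2) with $t=3h(G)$ to get a separator $S$ with $|S|\le42h(G)\sqrt n$. Either $|S|\ge n/6$, or some union of components of $G-S$ has order between $n/6$ and $n/2$. In both cases $|S|\ge an/6$. Thus
$$h(G)^2\ge a^2n/252^2\ge a^{103}n\psi(d).$$

From now on $d\ge a^{-100}$. It suffices to prove $h(G)^2\ge a^{100}nd/\log d$.

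**Case 2: $d\ge n^{1/100}$.** If $n<a^{-8}d$, apply (T1) to $G$ with $r=ad$. This gives $h(G)^2\ge c^2a^{10}nd/\log d$.

Otherwise apply Proposition 8 with $L$ as large as possible, so that $L\ge\frac12a^4\sqrt{n/d}$. Then $\Gamma$ is a minor of $G$ of average degree at least $2a^{26}dL\ge a^{30}\sqrt{nd}$. Since $\log n\le100\log d$, (T1) gives $h(G)^2\ge a^{61}nd/\log d$.

**Case 3: $a^{-100}\le d<n^{1/100}$.** Apply Proposition 8 with $n^{1/10}\le L<2n^{1/10}$. Replace $\Gamma$ by a spanning bipartite subgraph with at least half its edges. Call its parts $\mathcal A,\mathcal B$, and let $m$ be its number of edges. Then $a^{27}nd\le m\le nd$. Put
$$t=\Big\lfloor\sqrt{m/(12\log d)}\Big\rfloor.$$
Since $a\ge d^{-1/100}$, we have
$$8n\le t^2\le nd\qquad\text{and}\qquad2Ld\le t.\tag{5}$$

*Grouping.* Colour the pieces independently and uniformly with $t$ colours. Fix colours $i\ne j$. The events "$P$ has colour $i$" for $P\in\mathcal A$ and "$P$ has colour $j$" for $P\in\mathcal B$ are mutually independent. The expected number of edges of $\Gamma$ for which both events occur is $\mu=m/t^2\ge12\log d$. The sum of the joint probabilities over ordered pairs of distinct edges sharing an end is at most $2mLd/t^3\le\mu$.

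By Janson's inequality [2], colours $i$ and $j$ are joined by no edge of $\Gamma$ with probability at most $e^{-\mu/2}\le d^{-6}$. Fix a colouring with at most $t^2/(2d^6)$ such pairs of colours.

*Connecting the groups.* Start Lemma 7 afresh in the $(a/4)$-expander $G[U]$. As long as the number $y$ of newly spent vertices is at most $an/128$, the reservoir is an $(a/16)$-expander and has lost at most $20y/a$ vertices. By (1), any two of its vertices are joined inside it by a path with at most $100a^{-1}\log n$ vertices.

Process the colours in turn. For colour $i$, take all pieces $P$ of that colour for which $R(P)$ meets the current $U$. Choose one vertex from each such $R(P)\cap U$, and join these vertices by shortest paths in $G[U]$. Spend the union of the paths. Together with those pieces, it forms a set $B_i$ that is connected or empty. The sets $B_i$ are pairwise disjoint. In this phase the reservoir loses at most
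$$\frac{20}a\cdot\frac nL\cdot\frac{100\log n}a\le n^{0.91}$$
vertices.

Call a piece *spoiled* if now $|R(P)\cap U|<L/2$. Every unspoiled piece of colour $i$ is contained in $B_i$. There are at most $2n^{0.91}/L$ spoiled pieces, and they meet at most $2n^{0.91}d\le t^2/(2d^6)$ edges of $\Gamma$.

Define a graph $J$ on the colours by joining $i$ and $j$ if $\Gamma$ has an edge between unspoiled pieces of these colours. Then $J$ has at most $t^2/d^6$ non-edges. Let $I$ be the set of colours with at most $t/d^5$ non-neighbours in $J$. We have $|I|\ge t-2t/d\ge t/2$.

Each $i\in I$ has degree at least $t/2$ in $J$, so at least $t/(2Ld)$ unspoiled pieces have colour $i$. Let $R_i$ be the union of their sets $R(P)\cap U$. The sets $R_i\subseteq N(B_i)\cap U$ are pairwise disjoint, and $|R_i|\ge t/(4d)$.

*Adding the missing edges.* Continue with the same reservoir. Call $i\in I$ *active* while $|R_i\cap U|\ge t/(8d)$. By (5), this threshold is at least $n/(td)$.

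Process the colours $i\in I$ in turn, skipping inactive ones. Apply Lemma 6 in $G[U]$, with $k=td$, to the set $R_i\cap U$ and the sets $R_j\cap U$ for all active non-neighbours $j$ of $i$ in $J$. There are at most $2t/d^5$ sets. We obtain a connected set $T_i\subseteq U$ meeting all of them, with
$$|T_i|\le71\cdot\frac{16}a\sqrt{\frac{2t}{d^5}\cdot td}\le\frac t{a^2d^2}.$$
Spend $T_i$.

The two phases together spend at most $n^{0.91}+t^2/(a^2d^2)\le an/128$ vertices, so Lemma 7 applies throughout. The reservoir loses at most
$$n^{0.91}+\frac{20t^2}{a^3d^2}\le\frac{21t^2}{a^3d^2}$$
vertices in all. A colour becomes inactive only when $R_i$ has lost at least $t/(8d)$ vertices. Hence at most $168t/(a^3d)\le t/4$ colours become inactive.

At least $t/4$ colours of $I$ therefore stay active throughout. For these colours, the sets $B_i\cup T_i$ are disjoint, and each is connected because $T_i$ meets $R_i$. Any two are adjacent, since either $ij\in E(J)$ or $T_i$ meets $R_j$. Thus
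$$h(G)^2\ge t^2/16\ge a^{28}nd/\log d.\qquad∎$$

## 5. Proof of Theorem 2

**Lemma 9.** There is an absolute constant $\delta_0>0$ such that, for $0<\delta\le\delta_0$, every $n$-vertex graph $G$ has a set $S$ of at most $\delta n$ vertices with the following property. If a component $C$ of $G-S$ has more than $n/2$ vertices, then
$$n\,\psi(\Delta(C))\le\delta^{-104}h(G)^2.$$

*Proof.* The case $n=1$ is trivial, so let $n\ge2$. Put $a=\delta/3$, $U=V(G)$ and $S=\emptyset$.

While $|U|>n/2$ and $G[U]$ is not an $a$-expander, choose $X\subseteq U$ with $|X|\le|U|/2$ and $|N(X)\cap U|<a|X|$. Add $N(X)\cap U$ to $S$, and remove $X\cup N(X)$ from $U$. At the end $|S|\le an$, and every component of $G-S$ not contained in $U$ has at most $n/2$ vertices. We are done unless $G[U]$ is an $a$-expander with $|U|>n/2$.

In that case let $d$ be the least positive integer with $a^{103}|U|\psi(d)>h(G)^2$. Let $F$ be an edge-maximal spanning subgraph of $G[U]$ with $\Delta(F)\le d$. By Theorem 3, $e(F)<ad|U|$. So fewer than $2an$ vertices have degree $d$ in $F$. Add them to $S$, which now has size at most $\delta n$.

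By maximality, every edge of $G[U\setminus S]$ belongs to $F$, so this graph has maximum degree at most $d-1$. If $d=1$, its components are single vertices. Otherwise the minimality of $d$ gives
$$n\psi(d-1)\le2a^{-103}h(G)^2\le\delta^{-104}h(G)^2.\qquad∎$$

*Proof of Theorem 2.* We use the standard recursive charging argument for separators. Write $w(C)=|C|\psi(\Delta(C))$, and put
$$\delta_1=\varepsilon\min\{\delta_0,1/200\},\qquad W=2\delta_1^{-104}h(G)^2.$$
While some current component $C$ has $w(C)>W$, apply Lemma 9 to $C$ with
$$\delta=\delta_1\big(W/w(C)\big)^{1/104}.$$
Delete the resulting set, and charge $\delta$ to each vertex of $C$. Since $\delta^{-104}h(C)^2\le w(C)/2$, every new component $C'$ has $w(C')\le w(C)/2$.

The components in which a fixed vertex is charged have weights exceeding $W$, and these weights at least halve each time. Its total charge is therefore at most
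$$\delta_1\sum_{j\ge0}2^{-j/104}\le200\delta_1\le\varepsilon.$$
So at most $\varepsilon|G|$ vertices are deleted, and every final component has $w(C)\le W$. Finally, $\Delta(C)+1\le|C|\le W$, which gives $e(C)\le W\log(W+1)$. ∎

## 6. Proof of Theorem 1

Let $r(s,k)$ denote the Ramsey number. Implied constants in this section may depend on $s$.

### Finding the minors

We use two theorems of Ajtai, Komlós and Szemerédi [1]; for the first, see also Shearer [19].

- Every triangle-free graph $C$ has $\alpha(C)=\Omega\big(|C|/\psi(\Delta(C))\big)$.
- For fixed $s\ge3$, $r(s,k)=O\big(k^{s-1}/(\log k)^{s-2}\big)$.

Let $G$ be $K_s$-free, and write $\rho=\rho(G)$. We may assume $\rho$ is large. Apply Theorem 2 with $\varepsilon=1/2$. The components of $G-S$ have total order at least $|G|/2$, and their independence numbers sum to at most $\alpha(G)$. Hence some component $C$ has $\rho(C)\ge\rho/2$, and
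$$h(G)^2=\Omega\big(|C|\,\psi(\Delta(C))\big).\tag{6}$$

Let $k=\alpha(C)$. From $|C|<r(s,k+1)$ we get $\rho=O\big((k/\log(k+1))^{s-2}\big)$. Therefore $k=\Omega(\rho^{1/(s-2)}\log\rho)$, and
$$|C|\ge k\rho/2=\Omega\big(\rho^{1+1/(s-2)}\log\rho\big).\tag{7}$$

For every $s$, the greedy bound gives $\Delta(C)+1\ge\rho(C)$, so $\psi(\Delta(C))=\Omega(\rho/\log\rho)$. By (6) and (7),
$$h(G)^2=\Omega\big(\rho^{2+1/(s-2)}\big).$$
For $s=3$ we have the stronger bound $\psi(\Delta(C))=\Omega(\rho)$, and so
$$h(G)^2=\Omega(\rho^3\log\rho).$$
These are the claimed lower bounds on $h$. Inverting them gives the upper bounds on $f_s(t)$.

### Sharpness for $s\ge4$

Bradač [4] proved that $r(s,k)\ge k^{s-1}/(\log k)^{O(1)}$. Put $k=\lfloor(t-1)^{2/(2s-3)}\rfloor$, and take a $K_s$-free graph $G$ on $r(s,k)-1$ vertices with $\alpha(G)<k$. The Erdős–Szekeres bound gives $|G|\le k^{s-1}$ and $\Delta(G)<r(s-1,k)\le k^{s-2}$. Thus $2e(G)\le k^{2s-3}<t(t-1)$, so $G$ has no $K_t$ minor. Also $\rho(G)\ge k^{s-2}/(\log k)^{O(1)}$, as required.

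### Sharpness for $s=3$

We use the main technical theorem of Guo and Warnke [10], applied to the complete graph. It gives a constant $\beta_0>0$ such that the following holds for every sufficiently large constant $\lambda$ and all sufficiently large $N$. Put
$$p=\sqrt{\beta_0(\log N)/N},\qquad k=\big\lceil\lambda\sqrt{N\log N}\,\big\rceil.$$
Then there is a triangle-free graph $G_0$ on $N$ vertices in which any two disjoint $k$-sets are joined by between $pk^2/2$ and $3pk^2/2$ edges. By averaging, $e(G_0)\le pN^2$.

Form $G$ by keeping each edge of $G_0$ independently with probability $1/2$. The probability that some two disjoint $k$-sets are joined by no edge of $G$ is at most $N^{2k}2^{-pk^2/2}$. This is $o(1)$ when $\lambda$ is large. So with high probability $\alpha(G)<2k$, and $\rho(G)=\Omega(\sqrt{N/\log N})$.

We bound $h(G)$ by a first moment argument, as in [3]. Let
$$\ell=\Big\lceil4\sqrt{pN^2/\log N}\Big\rceil=\Theta\big(N^{3/4}(\log N)^{-1/4}\big).$$
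Fix $\ell$ disjoint vertex sets. At least half of the $\binom\ell2\ge\ell^2/4$ pairs of these sets are joined by at most $8pN^2/\ell^2\le\frac12\log N$ edges of $G_0$. Each such pair is non-adjacent in $G$ with probability at least $N^{-0.35}$, independently of the other pairs. Hence
$$\Pr\big(h(G)\ge\ell\big)\le(\ell+1)^N\exp\big(-\ell^2N^{-0.35}/8\big)=o(1).$$

Given a large $t$, choose the largest $N$ with $\ell\le t$. We obtain a triangle-free graph with no $K_t$ minor and $\rho=\Omega\big(t^{2/3}/(\log t)^{1/3}\big)$. ∎

## 7. The corollaries

*Proof of Corollary 4.* Let $x=\lfloor\beta n/t\rfloor\ge1$. Every $x$-set has at least $xt\ge\beta n/2$ neighbours, and in particular $x\le n/3$. Take $S$ from Theorem 2 with $\varepsilon=\beta/8$.

Fewer than $x$ vertices of $G-S$ have degree below $t/2$ in $G-S$. Otherwise some $x$-set would have fewer than $xt/2+\varepsilon n<xt$ neighbours.

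Fewer than $x$ vertices lie in components of $G-S$ of order below $\varepsilon n$. Otherwise a union $Y$ of such components would satisfy $x\le|Y|<x+\varepsilon n$, and an $x$-subset of $Y$ would have fewer than $2\varepsilon n<xt$ neighbours.

Since $2x+\varepsilon n<n$, some component $C$ has $|C|\ge\varepsilon n$ and $\Delta(C)\ge t/2$. Theorem 2 now gives $h(G)^2=\Omega_\beta(nt/\log t)$. ∎

*Proof of Corollary 5.* We choose a subgraph by an extremal rule in the style of Komlós and Szemerédi [11]. Put $\gamma=1/105$ and
$$g(x)=d\Big(1-\tfrac14(b/x)^\gamma\Big).$$
Choose a subgraph $H$ of minimum order $N\ge b$ with average degree at least $g(N)$. The graph $G$ itself is a candidate. Since $g$ is increasing and $g(3N/4)\ge d/2$, every subgraph of order at most $3N/4$ has average degree at most $g(3N/4)$.

Apply Lemma 9 to $H$ with $\delta=\kappa(b/N)^\gamma$, where $\kappa>0$ is a small absolute constant. If $H-S$ has a component of order above $N/2$ and maximum degree at least $\delta d$, then
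$$h(G)^2\ge\delta^{104}N\psi(\delta d)\ge\delta^{105}N\psi(d)=\kappa^{105}b\,\psi(d),$$
and we are done.

Otherwise, delete the at most $\delta dN/2$ edges of the component of order above $N/2$, if there is one. Then $V(H)\setminus S$ splits into sets $V_1,V_2$ of size at most $2N/3$ with no remaining edge between them. Each set $S\cup V_i$ has size at most $3N/4$. Counting edges gives
$$g(N)\le(1+\delta)g(3N/4)+\delta d\le g(3N/4)+2\delta d.$$
But $g(N)-g(3N/4)=\frac d4\big((4/3)^\gamma-1\big)(b/N)^\gamma>2\delta d$ when $\kappa$ is small, a contradiction. ∎

## References

1. M. Ajtai, J. Komlós and E. Szemerédi, A note on Ramsey numbers, *J. Combin. Theory Ser. A* 29 (1980).
2. N. Alon and J. Spencer, *The Probabilistic Method*, Wiley, Chapter 8.
3. B. Bollobás, P. Catlin and P. Erdős, Hadwiger's conjecture is true for almost every graph, *European J. Combin.* 1 (1980).
4. D. Bradač, Off-diagonal Ramsey numbers, arXiv:2605.28793.
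5. M. Bucić, J. Fox and B. Sudakov, Clique minors in graphs with a forbidden subgraph, arXiv:2002.11100.
6. J. Conroy, H. Le and J. Spalding-Jamieson, $K_h$-minor-free graphs have balanced separators of size $O(h\sqrt n)$, arXiv:2611.00663.
7. P. Duchet and H. Meyniel, On Hadwiger's number and the stability number, *Ann. Discrete Math.* 13 (1982).
8. Z. Dvořák and L. Yepremyan, Independence number of triangle-free graphs with no clique minor, preprint, 2019 (as quoted in [5]).
9. N. Fountoulakis, D. Kühn and D. Osthus, The order of the largest complete minor in a random graph, *Random Structures Algorithms* 33 (2008).
10. H. Guo and L. Warnke, Packing nearly optimal Ramsey $R(3,t)$ graphs, *Combinatorica* 40 (2020); arXiv:1711.05877.
11. J. Komlós and E. Szemerédi, Topological cliques in graphs II, *Combin. Probab. Comput.* 5 (1996).
12. A. Kostochka, Lower bound of the Hadwiger number of graphs by their average degree, *Combinatorica* 4 (1984).
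13. M. Krivelevich and R. Nenadov, Complete minors in graphs without sparse cuts, *Int. Math. Res. Not.* (2021), 8996–9015.
14. M. Krivelevich and R. Nenadov, Minors in small-set expanders, arXiv:2503.06826.
15. M. Krivelevich and B. Sudakov, Minors in expanding graphs, *Geom. Funct. Anal.* 19 (2009).
16. C. Li, L. Xu and B. Zhou, Large complete minors from a Cheeger condition, arXiv:2609.15414.
17. X. Lin, On separators in $K_h$-minor-free graphs, arXiv:2610.40270.
18. S. Plotkin, S. Rao and W. Smith, Shallow excluded minors and improved graph decompositions, *Proc. SODA* (1994).
19. J. Shearer, A note on the independence number of triangle-free graphs, *Discrete Math.* 46 (1983).
20. A. Thomason, An extremal function for contractions of graphs, *Math. Proc. Cambridge Philos. Soc.* 95 (1984).
21. X. Wang and D. Yang, Embedding dense minors via crux, arXiv:2610.39957.
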